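\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{note}[theorem]{Note}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title{Hyperbolic Simply Connected Godeaux Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We construct simply connected surfaces of general type with $p_g=0$ and $K^2=1$ which contain no rational or elliptic curves. They are smoothings of a normal crossing surface whose dual complex is the dunce hat. By a recent theorem of Guo, Hou and Xie, they are Kobayashi hyperbolic. So a hyperbolic surface can have the least possible volume and be homeomorphic to a del Pezzo surface.
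\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a smooth complex projective surface. By a rational or elliptic curve on $S$ we mean an integral curve whose normalization has genus $0$ or $1$.

\begin{definition}
$S$ is \textbf{hyperbolic} if every holomorphic map $\CC\to S$ is constant. By \cite{Br}, this is equivalent to Kobayashi hyperbolicity.
\end{definition}

By the classification of surfaces and \cite{MM}, a hyperbolic $S$ has ample canonical class. Hence $K_S^2\ge1$ and $\chi(\OO_S)\ge1$.

\begin{definition}
A (numerical) \textbf{Godeaux surface} is a minimal surface of general type with $K_S^2=1$ and $p_g=q=0$.
\end{definition}

How small can the invariants of a hyperbolic surface be? Among simply connected surfaces, Duval \cite{Du} found a hyperbolic sextic in $\PP^3$, with $K^2=24$. Roulleau and Rousseau \cite{RR} studied the question for Horikawa surfaces (see also \cite{ANY}), and Liu \cite{Li} found hyperbolic double planes with $K^2=8$. Recently, the Green--Griffiths--Lang conjecture for surfaces was proved in a preprint of Guo, Hou and Xie.

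\begin{theorem}[Theorem 1.1 of \cite{GHX}]\label{ghx}
On a smooth projective surface of general type, the image of every nonconstant holomorphic map from $\CC$ lies in a rational or elliptic curve.
\end{theorem}

Together with Xu's theorem \cite{Xu}, this gives hyperbolic quintics, with $K^2=5$. We know of no earlier simply connected example with smaller $K^2$, and of none at all with $p_g=0$.

Theorem \ref{ghx} leaves open which surfaces have no rational or elliptic curves. The classical simply connected Godeaux surfaces do have them: Barlow's surfaces \cite{Ba} contain $(-2)$-curves, and the Craighero--Gattazzo surface \cite{DW} contains elliptic curves. The usual ways of excluding such curves do not apply to their deformations. There are no \'etale covers, every cohomology class stays algebraic, and there is no large linear system in which to vary the surface as in \cite{Cl}, \cite{Xu}. Our result is the following.

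\begin{theorem}\label{main}
There exists a simply connected Godeaux surface $S$ which contains no rational or elliptic curves.
\end{theorem}

\begin{corollary}\label{cor}
The surface $S$ is hyperbolic. In particular:
\begin{enumerate}
\item the least value of $K^2$ for a hyperbolic projective surface is $1$;
\item the blow-up of $\PP^2$ in eight points is homeomorphic to a hyperbolic surface;
\item there is a hyperbolic projective fourfold diffeomorphic to a rational Fano fourfold.
\end{enumerate}
\end{corollary}

The corollary uses Theorem \ref{ghx}. The proof of Theorem \ref{main} does not.

We obtain $S$ by smoothing a del Pezzo surface of degree $1$ glued to itself along two nodal anticanonical curves. Such glued surfaces were studied by Rollenske \cite{Ro}, who showed that the general one is not smoothable. Soukhanov \cite{So} showed that some of them become $d$-semistable after one more blow-up and can then be smoothed; the fundamental group was left open there. We need explicit equations, so we prove the smoothability again in Section \ref{smoothing}.

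Next we take the limit of a family of curves of genus at most $1$ on the smooth fibers. Winding numbers force the limit to contain a closed chain of rational curves. Its consecutive links have to match, and this gives relations between periods of the del Pezzo surface. Monodromy shows that these relations force every link to have class proportional to the anticanonical class. A first order deformation argument, in the spirit of \cite{Xu}, excludes such links. The use of the argument principle to control limits of curves in a normal crossing fiber is taken from Zaidenberg \cite{Za} and Duval \cite{Du}.

\section{Recollection on smoothing and periods}

Let $X$ be a compact normal crossing surface, whose components may intersect themselves, and let $\Delta=\Sing(X)$. The sheaf $T^1_X$ is a line bundle on $\Delta$. Where $X$ is given by $\xi_1\cdots\xi_r=0$, it is generated by the class of the deformation $\xi_1\cdots\xi_r=t$.

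\begin{definition}[\cite{Fr}]
$X$ is \textbf{$d$-semistable} if $T^1_X\simeq\OO_\Delta$.
\end{definition}

Fix such a trivialization and use local coordinates compatible with it. The map $\sum f_i\xi_i\partial_{\xi_i}\mapsto\sum f_i$ gives an exact sequence
\begin{equation}\label{logseq}
0\to T_X(\log)\to T_X\to\OO_\Delta\to0 .
\end{equation}

\begin{claim}[\cite{KN}, Section 2]\label{kn}
If $X$ is $d$-semistable and $H^2(X,T_X(\log))=0$, then $X$ has a formal deformation over $\CC[[t]]$ which is locally of the form $\xi_1\cdots\xi_r=t$.
\end{claim}

Now let $Y$ be a smooth rational surface and $P\in|-K_Y|$ an irreducible nodal curve. Let $u$ be a coordinate on the normalization of $P$, with the node at $u=0,\infty$. It identifies $\Pic^0(P)$ with $\CC^*$ by $\sum n_ip_i\mapsto\prod u(p_i)^{n_i}$.

\begin{definition}
The \textbf{period} $\chi_P(\beta)\in\CC^*$ of a class $\beta\in\Pic(Y)$ with $\beta\cdot P=0$ is the class of its restriction to $P$.
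\end{definition}

\begin{claim}[see \cite{Fr2}, Section 3]\label{per}
Let $\Omega_P$ be a $2$-form on $Y$ whose only pole is a simple pole along $P$, with residue $\pm du/u$. Represent $\beta$ by a cycle in $Y\setminus P$. Then
\[\chi_P(\beta)=\exp\Big(\pm\frac1{2\pi i}\int_\beta\Omega_P\Big).\]
\end{claim}

Finally, let $h_1,h_2$ be nowhere vanishing holomorphic functions on a Riemann surface. For a loop $\ell$ based at $p$, define the \textbf{symbol}
\[\{h_1,h_2\}_\ell=\exp\frac1{2\pi i}\Big(\int_\ell\log h_1\,d\log h_2-\log h_2(p)\int_\ell d\log h_1\Big).\]

\begin{claim}[see \cite{De}]\label{symbol}
The symbol is bimultiplicative in $h_1,h_2$ and is a character of the homology class of $\ell$. One has $\{h,h\}_\ell=\pm1$. If $\ell$ is a small circle around $\tau=0$, and $h_1=A\tau^k+\dots$ and $h_2=B\tau^l+\dots$ are meromorphic there, then $\{h_1,h_2\}_\ell=\pm A^l/B^k$.
\end{claim}

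\section{Example}

Let $\lambda,\mu\in\CC^*$, and let $\theta=(a,b)\in\CC^6$ be a pair of binary quadratic forms. Consider the surface $Y\subset\PP(1,1,2,3)$ given by
\[w^2=z^3+(x^2+y^2)z^2+64xy(\lambda x^4+\mu y^4)+xy\,a(x,y)\,z+x^2y^2\,b(x,y).\]
It is always smooth along $xy=0$, so it is smooth for general $\theta$ by Bertini's theorem. It is then a del Pezzo surface of degree $1$. Put $H=-K_Y$. The pencil $|H|$ consists of the level curves of $s=y/x$, and its base point is $o=\{x=y=0\}$.

In the coordinates $s$, $Z=z/x^2$, $W=w/x^3$, the equation is $W^2=F$, where
\begin{equation}\label{F}
F=Z^3+(1+s^2)Z^2+64(\lambda s+\mu s^5)+s\,a(s)Z+s^2b(s).
\end{equation}
Here $a(s)=a(1,s)$ and $b(s)=b(1,s)=b_0+b_1s+b_2s^2$.

The curves $P=\{y=0\}$ and $Q=\{x=0\}$ are nodal, with nodes $n_P$ and $n_Q$. They meet transversally at $o$. Their normalizations have the coordinates
\[u=\frac{w-xz}{w+xz},\qquad v=\frac{w-yz}{w+yz}.\]
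In each coordinate the node is at $0,\infty$ and the point $o$ is at $1$. On $P$ we have
\begin{equation}\label{param}
Z=\frac{4u}{(1-u)^2},\qquad W=\frac{4u(1+u)}{(1-u)^3}.
\end{equation}

\begin{note}\label{sym}
Exchanging $x$ and $y$ preserves the family. It exchanges $P$ with $Q$, $u$ with $v$, $\lambda$ with $\mu$, and $b_j$ with $b_{2-j}$. It replaces $(s,Z,W)$ by $(1/s,Z/s^2,W/s^3)$.
\end{note}

\begin{definition}
$X$ is the surface obtained from $Y$ by gluing the normalizations of $P$ and $Q$ by the rule $u+v=1$.
\end{definition}

The surface $X$ has normal crossings. Its singular curve $\Delta$ is the $u$-line with the points $0,1,\infty$ identified to one triple point. The dual complex has one vertex, one edge and one triangle, and is the dunce hat. The bundle $\omega_X$ pulls back to $K_Y+P+Q=H$, so it is ample and $\omega_X^2=1$.

Near the triple point write $X=\{\xi_0\xi_1\xi_\infty=0\}$, where $\xi_0,\xi_1,\xi_\infty$ agree to first order with $u$, $1-u$, $1/u$ on the respective axes. The three sheets are the germs of $Y$ at $n_P$, $n_Q$ and $o$.

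\begin{claim}\label{sheets}
Up to units which equal $1$ at the triple point, we have
\begin{align*}
s&=-\xi_0\xi_\infty/\lambda&&\text{on the sheet $\{\xi_1=0\}$ of $n_P$},\\
1/s&=\xi_1\xi_\infty/\mu&&\text{on the sheet $\{\xi_0=0\}$ of $n_Q$},\\
s&=\xi_0/\xi_1&&\text{on the sheet $\{\xi_\infty=0\}$ of $o$}.
\end{align*}
\end{claim}

\begin{proof}
At $n_P$, by \eqref{param}, $Z+W=8\xi_0$ and $Z-W=8\xi_\infty$ to first order. By \eqref{F}, $64\lambda s=W^2-Z^2$ to leading order. This is the first formula. The second follows by symmetry, because $1/v\sim-1/u$ at infinity. At $o$ the functions $xz/w$ and $yz/w$ are local coordinates. They agree to first order with $\xi_1/2$ and $\xi_0/2$.
\end{proof}

\begin{definition}
The \textbf{gate} is the point $g\in\Delta$ with $u=v=1/2$. Its preimages in $Y$ are $g_P\in P$ and $g_Q\in Q$.
\end{definition}

At $g_P$ we have $(s,Z,W)=(0,8,24)$, and $s$, $Z-8$ are local coordinates.

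\section{Smoothing}\label{smoothing}

\subsection{The obstruction bundle}
A line bundle of degree $0$ on $\Delta$ has a nowhere vanishing section on the normalization. Comparing the values of this section at $0,1,\infty$ identifies $\Pic^0(\Delta)$ with $(\CC^*)^3/\CC^*$.

\begin{lemma}\label{obs}
The bundle $T^1_X(-g)$ has degree $0$ and class $(\lambda:\mu:2\lambda\mu)$.
\end{lemma}

\begin{proof}
At a point of $\Delta$ other than the triple point, $X$ has a $P$-sheet and a $Q$-sheet. Let $\eta_P$ equal $s$ on the first and $0$ on the second. Let $\eta_Q$ equal $0$ on the first and $1/s$ on the second. The deformation $\eta_P\eta_Q=t$ defines a generator $e$ of $T^1_X$ away from the triple point.

By Claim \ref{sheets}, the generator defined by $\xi_0\xi_1\xi_\infty=t$ is asymptotic to
\[-\frac{e}{\lambda u},\qquad\frac{e}{\mu(1-u)},\qquad-\frac{e}{\lambda\mu u}\]
as $u$ tends to $0$, $1$, $\infty$. So the section $\frac{2u-1}{u(1-u)}\,e$ is regular on the normalization, and its only zero is a simple zero at $g$. Its values at $0,1,\infty$ are $\lambda,\mu,2\lambda\mu$.
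\end{proof}

From now on $\lambda=\mu=1/2$, so that $T^1_X(-g)$ is trivial.

\subsection{The family}

\begin{theorem}\label{smooth}
If $Y$ is smooth, then $X$ is the central fiber of a flat projective family $X_t$ over a disk, with the following local equations.
\begin{enumerate}
\item At the triple point: $\xi_0\xi_1\xi_\infty=t$.
\item At any other point of $\Delta$: $\eta_P\eta_Q=th$, with $h$ holomorphic. The restriction $h|_\Delta$ has a simple zero if the point is the gate, and is nonzero otherwise.
\end{enumerate}
For $t\ne0$ the surface $X_t$ is smooth and has ample canonical class.
\end{theorem}

\begin{proof}
Let $Y'$ be the blow-up of $Y$ at $g_Q$, and $D'=P'+Q'$ the strict transform of $P+Q$. Glue $Y'$ as before to get $X'$. Then $T^1_{X'}=T^1_X(-g)$, so $X'$ is $d$-semistable.

We first show that $H^2(T_{X'})=0$. A vector field on $X'$ is a vector field on $Y'$ which is tangent to $D'$ and whose restrictions to $P'$ and $Q'$ agree. Omitting direct images, we get
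\[0\to T_{X'}\to T_{Y'}(-\log D')\to T_{\PP^1}(-[0]-[1]-[\infty])\to0 .\]
The last term has no cohomology. Since $K_{Y'}=-Q'$, the group $H^2(T_{X'})$ is dual to a subspace of $H^0(\Omega^1_{Y'}(\log D'))$. This space is zero by the residue sequence, as $P'$ and $Q'$ are independent in $\Pic(Y')$.

The infinitesimal automorphism $1+\varepsilon\sum f_i\xi_i\partial_{\xi_i}$ multiplies the local equation by $1+\varepsilon\sum f_i$. So the map $H^1(T_{X'})\to H^1(\OO_\Delta)$ from \eqref{logseq} is, up to sign, the derivative of the class of $T^1$ along locally trivial deformations. Varying $\lambda$ and $\mu$ gives such deformations. By Lemma \ref{obs}, they already map onto $H^1(\OO_\Delta)$. Hence $H^2(T_{X'}(\log))=0$, and Claim \ref{kn} applies.

The contraction $\pi\colon X'\to X$ satisfies $R\pi_*\OO_{X'}=\OO_X$. So the formal deformation of $X'$ blows down to one of $X$ \cite{Wa}. Artin's theorem \cite{Ar}, applied to the Kuranishi space of $X$, gives a deformation over a disk which agrees with it to first order. The corresponding section of $T^1_X$ has no zeros away from $g$. Since $\deg T^1_X=1$, it has a simple zero at $g$.

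After rescaling $t$ we get the stated local equations. They show that the nearby fibers are smooth. The family is projective and $K_{X_t}$ is ample because $\omega_X$ is ample.
\end{proof}

\subsection{Topology}

\begin{claim}\label{top}
For small $t\ne0$, $X_t$ is a simply connected Godeaux surface.
\end{claim}

\begin{proof}
The group $\pi_1(\Delta)$ is generated by the images of two paths on the $u$-line, from $0$ to $\infty$ and from $1$ to $\infty$. The first closes up to a loop on $P$, the second to a loop on $Q$. Since $Y$ is simply connected, van Kampen's theorem gives $\pi_1(X)=1$.

Consider the specialization map $X_t\to X$ \cite[II.6.13]{GM}. The preimage of a small neighborhood of a point has the homotopy type of the Milnor fiber at that point. This is contractible away from $\Delta$, and a circle at a double point other than $g$. At the triple point it is a $2$-torus, whose fundamental group is generated by the circles of the nearby double points.

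At the gate the Milnor fiber is contractible, because $h$ is a coordinate and $X_t$ is the graph $h=\eta_P\eta_Q/t$. Each of the circles can be moved along $\Delta$ into a neighborhood of the gate, so it is null-homotopic in $X_t$. Thus all Milnor fibers are connected, and any covering of $X_t$ is trivial over each of them. Such a covering descends to $X$. Hence $\pi_1(X_t)=1$.

We have $K^2_{X_t}=\omega_X^2=1$. The exact sequence $0\to\OO_X\to\OO_Y\to\OO_{\PP^1}\to\CC\to0$ gives $\chi(\OO_{X_t})=1$. Since $q=0$, also $p_g=0$.
\end{proof}

\section{Curves}

From now on the six coordinates of $\theta$ are algebraically independent over $\QQ$. In particular $Y$ is smooth. We prove the following precise form of Theorem \ref{main}.

\begin{theorem}\label{precise}
For all but countably many $t$, the surface $X_t$ contains no rational or elliptic curves.
\end{theorem}

\subsection{Independence of periods}
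Let $\Lambda=H^\perp\subset\Pic(Y)$. A class in $\Lambda$ has two periods, $\chi_P$ and $\chi_Q$, computed in the coordinates $u$ and $v$. Let $s_i\in\CC^*$ be the values of $s$ on the singular members of $|H|$ other than $P$ and $Q$.

\begin{lemma}\label{indep}
Let $\beta,\beta'\in\Lambda$. Each of the following conditions implies $\beta=\beta'=0$.
\begin{enumerate}
\item $\chi_P(\beta)\chi_Q(\beta')\prod s_i^{n_i}\in\Qbar$ for some integers $n_i$.
\item There are $u,v\in\CC^*$ and integers $k,k'>0$ such that $u+v=1$ and both $u^k/\chi_P(\beta)$ and $v^{k'}/\chi_Q(\beta')$ lie in $\Qbar$.
\end{enumerate}
\end{lemma}

\begin{proof}
All these quantities are algebraic over $\QQ(\theta)$. So they extend to algebraic functions of the parameters, and the relations persist under analytic continuation. We continue them around the locus $\Sigma\subset\CC^6$ of singular surfaces.

\textbf{Step 1: the locus $\Sigma$.} Let $N$ be the variety of pairs consisting of a parameter and a singular point $(s_0,Z_0,0)$ of the corresponding surface. Here $s_0\in\CC^*$. The equations $F_Z=F=F_s=0$ can be solved for $a(s_0)$, $b(s_0)$, $b'(s_0)$. So $N$ is an $\mathbb{A}^3$-bundle over $\CC^*\times\CC$. It is irreducible of dimension $5$.

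Fix a point of $N$ which is generic over $\Qbar$. Write $\rho^2=F_{ZZ}/2=3Z_0+1+s_0^2$. Then $1,s_0,\rho$ are linearly independent over $\QQ$. The singularity is an ordinary node, because $F_{ZZ}\ne0$ and $F_{ss}$ involves the free parameter $b''(s_0)$.

Every other member of the pencil is at worst nodal, and the surface is smooth along it. Indeed, a cuspidal member at $s_*\ne s_0$ prescribes $a(s_*)$ and $b(s_*)$, which leaves a family of dimension $4$. A second singular point $(s_*,Z_*,0)$ must have $s_*\ne s_0$. The two points impose six linear conditions, which have rank $6$ unless $Z_0/s_0=Z_*/s_*$, and rank $5$ otherwise. This also leaves dimension at most $4$.

Thus $\Sigma$ is an irreducible hypersurface. Take the transversal disk at the chosen point obtained by adding $\varepsilon$ to $b_0$. As $\varepsilon\to0$, exactly two of the $s_i$, say $s_\pm$, collide at $s_0$. They are holomorphic in $\sqrt\varepsilon$. The loop around $\varepsilon=0$ exchanges them and fixes the other $s_i$. It acts on $\Lambda$ by $\beta\mapsto\beta+(\beta\cdot\gamma)\gamma$, where $\gamma$ is the vanishing cycle.

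\textbf{Step 2: periods of $\gamma$.} In Claim \ref{per} we can take
\[\Omega_P=\frac{ds\wedge dZ}{sW},\qquad\Omega_Q=s\,\Omega_P .\]
Near the node, the Morse lemma with parameters gives $F=\zeta^2+G(s,\varepsilon)$, where $\partial\zeta/\partial Z=\rho$ at the node and $G$ has the roots $s_\pm$. The sphere $\gamma$ is fibered in circles over the segment $[s_-,s_+]$. The integral of $d\zeta/W$ over each circle is $\pm2\pi i$. Put $\kappa=(s_+-s_-)/(s_0\rho)$. As $\varepsilon\to0$ we get
\begin{equation}\label{asym}
\log\chi_P(\gamma)\sim\pm\kappa,\qquad\log\chi_Q(\gamma)\sim\pm s_0\kappa,\qquad\log(s_+/s_-)\sim\rho\kappa .
\end{equation}

For any $\beta\in\Lambda$, the class $2\beta+(\beta\cdot\gamma)\gamma$ is orthogonal to $\gamma$, so it is represented by a cycle away from the node. Therefore every period is bounded near a general point of $\Sigma$. On our disk it is holomorphic in $\sqrt\varepsilon$, with a nonzero limit.

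\textbf{Step 3: the relations.} Continue the given relation to the transversal disk along any path in $\CC^6\setminus\Sigma$. We show that $\beta\cdot\gamma=\beta'\cdot\gamma=0$.

In case (1), divide the monodromy transform of the relation by the relation itself. This gives $\chi_P(\gamma)^{\beta\cdot\gamma}\chi_Q(\gamma)^{\beta'\cdot\gamma}(s_+/s_-)^n=1$ for some integer $n$. By \eqref{asym},
\[\pm(\beta\cdot\gamma)\pm(\beta'\cdot\gamma)s_0+n\rho=0,\]
so all three coefficients vanish.

In case (2), $u$ and $v$ are holomorphic in $\sqrt\varepsilon$, with nonzero limits $u_0$ and $v_0$. Subtract the relation $u+v=1$ from its transform and use \eqref{asym}:
\[\frac{\beta\cdot\gamma}{k}\,u_0\pm\frac{\beta'\cdot\gamma}{k'}\,s_0v_0=0 .\]
Suppose that one of the intersection numbers is nonzero. Then both are, and $u_0=rs_0/(1+rs_0)$ for some $r\in\QQ^*$.

All branches of $u$ are holomorphic off $\Sigma$ and bounded near a general point of $\Sigma$. So $u$ satisfies a monic equation whose coefficients are polynomials over $\Qbar$ in the parameters. Our point of $N$ is generic, so the function $rs_0/(1+rs_0)$ satisfies this equation identically on $N$. This is impossible, because it has a pole along the nonempty divisor $s_0=-1/r$.

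\textbf{Step 4: invariant classes.} The group $\pi_1(\CC^6\setminus\Sigma)$ is generated by the conjugates of a small loop around $\Sigma$. So $\beta$ and $\beta'$ are invariant under monodromy. A nonzero multiple of each is therefore the restriction of a divisor on the total space of the family.

The part $xy\ne0$ of the total space is an open subset of an affine space, since $W^2=F$ can be solved for $b_0$. Its Picard group is trivial. Hence $\beta$ and $\beta'$ are rational combinations of $P$ and $Q$, that is, multiples of $H$. As they lie in $H^\perp$, they are zero.
\end{proof}

\subsection{Curves on the normalization}
Let $\Gamma$ be a smooth connected projective curve, and $f\colon\Gamma\to Y$ a nonconstant map with image not contained in $P\cup Q$. We write its class as
\[f_*\Gamma=mH+\beta,\qquad m>0,\quad\beta\in\Lambda .\]

\begin{definition}
A point $p\in\Gamma$ is a \textbf{gate point} if $f(p)=g_P$ and $\ord_p(Z-8)\ge\ord_p s$, or if $f(p)=g_Q$ and the symmetric inequality holds. All other points of $f^{-1}(P\cup Q)$ are \textbf{punctures}.
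\end{definition}

\begin{lemma}\label{one}
$\Gamma$ has a puncture over $P$ and a puncture over $Q$. If it has only one puncture in all, then this puncture lies over $o$, and $f(\Gamma)$ is a member of $|H|$.
\end{lemma}

\begin{proof}
Suppose that there are no punctures over $P\setminus\{o\}$. Then $f_*\Gamma$ cuts out $ng_P+(m-n)o$ on $P$ for some $n\geq0$, so $\chi_P(\beta)=2^{-n}$. By Lemma \ref{indep}, $\beta=0$, and hence $n=0$. So $f(\Gamma)$ meets $P$ at $o$ and nowhere else, and there is a puncture over $o$. The same holds for $Q$. This proves the first statement.

A unique puncture must therefore lie over $o$. By what was just shown, it is the only possible zero or pole of $s$ on $\Gamma$. So $s$ is constant.
\end{proof}

\begin{lemma}\label{two}
Suppose that $\Gamma$ is rational and has exactly two punctures, one over $P\setminus\{o\}$ and one over $Q\setminus\{o\}$. Then $\beta\ne0$.
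\end{lemma}

\begin{proof}
Suppose that $\beta=0$. The hypotheses pass to the normalization of $f(\Gamma)$, so we assume that $f$ is birational onto its image. Choose a coordinate $\tau$ on $\Gamma$ with the puncture over $P$ at $0$ and the other at $\infty$. Note that $f(\Gamma)$ avoids $o$.

Since $\theta$ is generic over $\Qbar$, such maps exist in a holomorphic family over some ball in $\CC^6$, with constant numbers of gate points and constant orders of contact. The point $f(0)\in P$ does not move in this family. Indeed, either it is the node, or its coordinate satisfies $u^k2^{k-m}=\chi_P(\beta)=1$, where $k=\ord_0s$. The same holds for $f(\infty)\in Q$.

Let $\delta_j$ be the derivative with respect to $b_j$ at fixed $\tau$. Consider the rational forms on $\Gamma$
\[\nu_j=\frac{\delta_jZ\,ds-\delta_js\,dZ}{s}\quad(j=0,1,2),\qquad\omega_j=\frac{\nu_{j+1}-s\nu_j}{W}\quad(j=0,1).\]

\textbf{Step 1: $\nu_j$ is regular where $s\ne\infty$, and $s^{-2}\nu_j$ is regular where $s\ne0$.} By Note \ref{sym} the two statements are symmetric, and only the zeros of $s$ need checking. Near a gate point, $Z=8+s\psi$ with $\psi$ holomorphic in $\tau$ and in the parameters. So $\nu_j=\delta_j\psi\,ds-\delta_js\,d\psi$ is regular. At $\tau=0$ the function $\delta_js/s$ is regular, the form $ds/s$ has a simple pole, and $\delta_jZ$ vanishes because $f(0)$ does not move.

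\textbf{Step 2: $\omega_j=c_j\,d\tau/\tau$ with $c_j$ constant.} The field $\partial_{b_{j+1}}-s\,\partial_{b_j}$ annihilates the polynomial \eqref{F}, so it is tangent to the total space of the family of surfaces. Subtract it from the field $\delta_{j+1}-s\delta_j$, which is defined along $\Gamma$ in the same total space. The result is a field $V_j$ along $\Gamma$ which is tangent to the surface. Up to sign, $\omega_j$ is the contraction of $\Omega_P$ with $V_j$. Hence $\omega_j$ is regular where $s\ne0,\infty$. It is regular at the gate points over $P$ by Step 1, because $W=24$ there.

Near $\tau=0$, both fields are logarithmic along the normal crossing divisor $\{s=0\}$. The first annihilates $s$. For the second, a local equation of each branch of this divisor pulls back to a power of $\tau$ times a unit. So $V_j$ is logarithmic, and so is $\tau\partial_\tau$. Thus $\Omega_P(V_j,\tau\partial_\tau)$ is regular, and $\omega_j$ has at most a simple pole at $0$.

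The symmetry of Note \ref{sym} exchanges $\omega_0$ and $\omega_1$. This gives the same statements over $Q$.

\textbf{Step 3: $\nu_j=0$.} Near a general value $s_*$, write the $m$ sheets of $\Gamma$ as $(Z_l(s),W_l(s))$. The forms $\nu_j$ do not depend on the choice of parameter on $\Gamma$. So on the $l$-th sheet $\nu_j=(\partial Z_l/\partial b_j)\,ds/s$.

Move the parameters in the direction $\partial=\partial_{b_{j+1}}-s_*\partial_{b_j}$. The elliptic curve $\{s=s_*\}$ does not change. The divisor cut on it by $\Gamma$ stays equivalent to $mo$, because $\beta=0$. By Abel's theorem, $\sum_l\partial Z_l/W_l=0$ at $s_*$. So the trace of $\omega_j$ under the map $s\colon\Gamma\to\PP^1$ is zero. The trace of $d\tau/\tau$ has residue $1$ at $s=0$, hence $c_j=0$.

Therefore $\nu_1=s\nu_0$ and $\nu_2=s^2\nu_0$. By Step 1, the form $\nu_0=s^{-2}\nu_2$ is regular on all of $\Gamma\simeq\PP^1$. So all $\nu_j$ vanish.

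\textbf{Step 4: contradiction.} By Step 3, the image of $\Gamma$ in the $(s,Z)$-plane does not depend on $b$. Let $\bar\Gamma$ be its normalization, and $d$ the degree of $s$ on $\bar\Gamma$. On $\bar\Gamma$ we have
\[F/s^3=R+b_0/s+b_1+b_2s,\]
with $R$ independent of $b$. For general $b$, the polar divisor of this function is at least the sum of the divisors of zeros and poles of $s$, and its zeros are simple. So it has at least $2d$ zeros, and $\Gamma\to\bar\Gamma$ is a double cover branched at all of them.

Since $\Gamma$ is rational, there are only two branch points. Hence $d=1$ and $F/s^3$ has a simple pole at $s=0$. Then $W^2=F$ has a double zero there. So $\Gamma$ has two points over $P$, both with $W=0$. Neither is a gate point, which contradicts the hypothesis.
\end{proof}

\subsection{Limits of curves}
Suppose that Theorem \ref{precise} fails. A rational curve is an image of an elliptic one, so uncountably many $X_t$ receive a nonconstant map from a smooth curve of genus $1$. The space of stable maps to the fibers has countably many irreducible components, each proper over the disk. So one of them surjects onto the disk, and its general point is such a map. After a base change, we obtain nonconstant maps $C_t\to X_t$ from smooth curves of genus $1$, converging to a nonconstant stable map $C\to X$.

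By a \textbf{component} we mean the normalization of a non-contracted irreducible component of $C$. There are two kinds.
\begin{itemize}
\item A \textbf{$Y$-component} does not map into $\Delta$. It lifts to $Y$, and its punctures were defined above.
\item A \textbf{$\Delta$-component} covers the $u$-line. Its punctures are the points over $0$, $1$ and $\infty$.
\end{itemize}

\begin{definition}
A \textbf{junction} is a connected component of the union of the contracted curves, the nodes and the punctures of $C$. A \textbf{branch} at a junction $J$ is a point of a component which lies over $J$.
\end{definition}

Let $\mathcal G$ be the graph whose vertices are the components and the junctions, and whose edges are the branches. Give each vertex its arithmetic genus, which is $0$ for a point. The sum of these genera and of $b_1(\mathcal G)$ is $1$.

Each junction $J$ maps to a point of $X$. Small circles around its branches deform to loops on $C_t$. These loops bound a compact surface $B_J\subset C_t$, which maps into a small neighborhood of that point.

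\begin{lemma}\label{double}
If $J$ maps to a double point, then its branches cannot all be punctures of $Y$-components lying on the same sheet.
\end{lemma}

\begin{proof}
Suppose that they are all punctures on the $P$-sheet. At each of them $\ord h<\ord s$. This is clear away from the gate. At the gate, $h$ restricts on this sheet to a unit times $Z-8$ plus a multiple of $s$, and $\ord(Z-8)<\ord s$. So $\eta_Q=th/\eta_P$ has negative winding number on every boundary loop of $B_J$. But $\eta_Q$ is holomorphic on $B_J$.
\end{proof}

Suppose now that $J$ maps to the triple point. The \textbf{vector} of a branch is the triple of winding numbers of $(\xi_0,\xi_1,\xi_\infty)$ on its loop. Since $\xi_0\xi_1\xi_\infty=t$, the entries add up to zero. The functions $\xi_i$ have no zeros on $B_J$, so
\begin{equation}\label{balance}
\text{the vectors of the branches at $J$ add up to zero.}
\end{equation}
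For a branch of a $Y$-component, the signs of the entries are
\[(+,-,+)\ \text{at }n_P,\qquad(-,+,+)\ \text{at }n_Q,\qquad(+,+,-)\ \text{at }o .\]
For a branch of a $\Delta$-component over $i\in\{0,1,\infty\}$, the entry of $\xi_i$ is the ramification index.

If an edge disconnects $\mathcal G$, we call one of its two sides a \textbf{tail} when that side is a tree whose vertices all have genus $0$.

\begin{lemma}\label{tails}
Let $p$ be a branch of a component $\Gamma$ at a junction $J$, and suppose that it disconnects $\mathcal G$.
\begin{enumerate}
\item If the side of $\Gamma$ is a tail, then $\Gamma$ covers a singular member $\{s=s_i\}$ of $|H|$. The branch $p$ lies over $o$, and its vector is a positive multiple of $(1,1,-2)$.
\item If the side of $J$ is a tail and $p$ is a puncture, then $\Gamma$ is a $\Delta$-component, and $p$ is a ramification point over $\infty$.
\end{enumerate}
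\end{lemma}

\begin{proof}
We prove both statements by induction on the size of the tail.

(2) All other branches at $J$ satisfy (1). If $J$ does not map to the triple point, there are none, and this contradicts Lemma \ref{double}. So $J$ maps to the triple point. By \eqref{balance}, the vector of $p$ is $(-n,-n,2n)$ with $n\ge0$. This is possible only for a branch of a $\Delta$-component over $\infty$, with ramification index $2n$.

(1) All punctures of $\Gamma$ other than $p$ satisfy (2). A $\Delta$-component has punctures over both $0$ and $1$, so $\Gamma$ is a $Y$-component. Then it has no punctures other than $p$. By Lemma \ref{one}, $p$ lies over $o$ and $\Gamma$ covers a member of $|H|$. This member is singular because $\Gamma$ is rational. Since $s$ is a nonzero constant on $\Gamma$, Claim \ref{sheets} gives $\ord_p\xi_0=\ord_p\xi_1$.
\end{proof}

\begin{lemma}\label{chain}
The graph $\mathcal G$ contains a cycle. Each component on the cycle is a rational $Y$-component with exactly two punctures, one over $P\setminus\{o\}$ and one over $Q\setminus\{o\}$. These are its two edges in the cycle. Each junction on the cycle joins a puncture over $P$ to a puncture over $Q$.
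\end{lemma}

\begin{proof}
Suppose that $\mathcal G$ is a tree, and consider its vertex of genus $1$. If it is a junction, then all its branches satisfy Lemma \ref{tails}(1), which contradicts \eqref{balance}. If it is a component, then all its punctures satisfy Lemma \ref{tails}(2). This is impossible for a $\Delta$-component, which has a puncture over $0$. It is impossible for a $Y$-component, which has a puncture by Lemma \ref{one}.

So $\mathcal G$ is a cycle with tails attached, and all vertices have genus $0$. Let $\Gamma$ be a component on the cycle. Its punctures outside the cycle satisfy Lemma \ref{tails}(2).

Suppose that $\Gamma$ is a $\Delta$-component. Then its two edges in the cycle are its only points over $0$ and $1$. By the Hurwitz formula it is unramified over $\infty$, which contradicts Lemma \ref{tails}(2). Hence $\Gamma$ is a $Y$-component, and all its punctures are edges of the cycle.

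Consider a junction on the cycle which maps to the triple point. By \eqref{balance} and Lemma \ref{tails}(1), the vectors of its two edges in the cycle add up to $(-n,-n,2n)$ with $n\ge0$. If one of them were at $o$, the other would have two negative entries. If both were at $n_P$, or both at $n_Q$, the first or the second entry of the sum would be positive. So one is at $n_P$ and the other at $n_Q$.

In particular $\Gamma$ avoids $o$. By Lemma \ref{one}, its two edges in the cycle are punctures, one over $P$ and one over $Q$. Finally, a junction on the cycle which maps to a double point has no other branches, by Lemma \ref{tails}(1). Lemma \ref{double} shows that its two branches lie on different sheets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Take a junction $J$ on the cycle. It joins the puncture $p$ over $P$ of a component $\Gamma$ to the puncture $p'$ over $Q$ of a component $\Gamma'$, where possibly $\Gamma=\Gamma'$. Let their classes be $mH+\beta$ and $m'H+\beta'$. We show that $\beta=0$, which contradicts Lemma \ref{two}.

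\textbf{Case 1: $J$ maps to a double point.} The coordinates $u$ and $v$ of the images of $p$ and $p'$ satisfy $u+v=1$. Let $k,k'$ be the orders of contact there. All other points of $\Gamma$ over $P$, and of $\Gamma'$ over $Q$, are gate points. So
\[\chi_P(\beta)=u^k\,2^{k-m},\qquad\chi_Q(\beta')=v^{k'}\,2^{k'-m'}.\]
Lemma \ref{indep}(2) gives $\beta=0$.

\textbf{Case 2: $J$ maps to the triple point.} Then $p$ lies over $n_P$ and $p'$ over $n_Q$. In a local coordinate at $p$ write $\xi_0=A\tau^k+\dots$ and $\xi_\infty=B\tau^l+\dots$. At $p'$ write $\xi_1=A'\tau^{k'}+\dots$ and $\xi_\infty=B'\tau^{l'}+\dots$. Put
\[\sigma=A^l/B^k,\qquad\sigma'=(A')^{l'}/(B')^{k'}.\]

The divisor $f_*\Gamma$ has the local equation $\prod(\xi_\infty-\xi_\infty(\tau))$ at $n_P$, where $\tau$ runs over the $k$ small solutions of $\xi_0(\tau)=\xi_0$. Its restrictions to the two branches of $P$ are $\pm\sigma^{-1}u^l+\dots$ and $u^{-k}+\dots$. On the normalization of $P$, the divisor of $f_*\Gamma-mQ$ is the divisor of the function $u^l(u-1/2)^{m-k-l}/(u-1)^m$. This function has rational leading coefficients at $0$ and $\infty$. Comparing the two branches, we see that $\chi_P(\beta)^{\pm1}$ is a rational multiple of $\sigma$. Likewise, $\chi_Q(\beta')^{\pm1}$ is a rational multiple of $\sigma'$.

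By Claim \ref{symbol}, the product of $\{\xi_0,\xi_1\}$ over the boundary loops of $B_J$ is $1$. We compute the factors using $\xi_0\xi_1\xi_\infty=t$.
\begin{itemize}
\item The loop of $p$ gives $\pm t^{-k}\{\xi_0,\xi_\infty\}^{-1}$, which is asymptotic to $\pm t^{-k}\sigma^{-1}$.
\item The loop of $p'$ gives $\pm t^{k'}\{\xi_\infty,\xi_1\}^{-1}$, which is asymptotic to $\pm t^{k'}\sigma'$.
\item Any other branch is as in Lemma \ref{tails}(1). By Claim \ref{sheets}, its factor tends to a power of some $s_i$, up to sign.
\end{itemize}
Letting $t\to0$, we get $k=k'$ and $\sigma^{-1}\sigma'\prod s_i^{n_i}=\pm1$. Lemma \ref{indep}(1), applied to $\pm\beta$ and $\pm\beta'$, gives $\beta=0$.
\end{proof}

Theorem \ref{main} follows from Theorem \ref{precise} and Claim \ref{top}.

\section{Consequences and prospects}

\begin{proof}[Proof of Corollary \ref{cor}]
The surface $S$ is hyperbolic by Theorems \ref{main} and \ref{ghx}. This gives (1).

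Noether's formula gives $c_2(S)=11$, so the intersection form of $S$ has signature $(1,8)$. It is therefore the form of a del Pezzo surface $Y$ of degree $1$. Both surfaces are simply connected, so they are homeomorphic by \cite{Fre}. This gives (2).

For (3) we argue as Catanese and LeBrun \cite{CL} did for Barlow's surface. By \cite{Wall}, $S$ and $Y$ are $h$-cobordant. Hence so are $S\times S$ and $Y\times Y$, and they are diffeomorphic by the $h$-cobordism theorem. The first is hyperbolic, and the second is rational and Fano.
\end{proof}

\begin{note}
Hyperbolicity is open in the Euclidean topology \cite{Br}. So hyperbolic surfaces fill a nonempty open subset of the moduli space of simply connected Godeaux surfaces. Algebraic points are dense in the Hilbert scheme, so some of these surfaces are defined over $\Qbar$.
\end{note}

The proof does not single out a particular value of $t$, and we do not determine whether $S$ is a deformation of Barlow's surface. It would also be interesting to treat the Godeaux surfaces with torsion, and the simply connected surfaces with $p_g=0$ and $K^2>1$. For this one would look for degenerations whose components have enough moduli for an analogue of Lemma \ref{indep}.

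\end{document}
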